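\documentclass[10pt, a4paper]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\me}{\mathrm{e}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Mbar}{\bar{M}}
\newcommand{\Ybar}{\bar{Y}}
\renewcommand{\Re}{\mathbf{Re}\,}
\renewcommand{\Im}{\mathbf{Im}\,}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Stationary Varifolds with Singular Sets of Positive Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

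\begin{abstract}
Let $V$ be a stationary rectifiable $m$-varifold in an open subset of $\R^n$ whose multiplicity is at least one. By Allard's theorem, $V$ is a smooth minimal submanifold on a dense open subset of its support. It is shown that, for all $2 \leq m < n$, the singular set can nevertheless carry all but an arbitrarily small fraction of the mass. One example is stable. In another, most of the mass lies on a set that meets every minimal $m$-submanifold in measure zero. Thus almost everywhere regularity, recently proved for integer multiplicities, is false in the generality of Allard's theorem. The examples are obtained by gluing thin two-sheeted pockets into a doubled minimal surface along the gaps of a Cantor set. The obstruction to the gluing is cancelled by a deformation that enters through the boundary.
\end{abstract}

\tableofcontents

\section{Introduction}

A rectifiable $m$-varifold $V$ in an open set $U \subset \R^n$ consists of a countably $m$-rectifiable set $M$ and a positive function $\theta$ on $M$, the \emph{multiplicity}, such that $\Vert V \Vert = \theta \, \Haus^m |_M$ is a Radon measure. It is \emph{stationary} if it is a critical point of mass, that is, if
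\begin{equation}
  \delta V(Z) \equiv \int \Div_M Z \; \dif \Vert V \Vert = 0
  \label{eqn:stationary}
\end{equation}
for every smooth vector field $Z$ with compact support in $U$. It is \emph{stable} if, in addition, the second derivative of mass along the flow of every such $Z$ is non-negative. The varifold is called \emph{integral} when $\theta$ takes integer values.

A point of the support is \emph{regular} if $V$ is, near that point, a constant multiple of a smooth embedded minimal submanifold. The remaining points form the closed set $\sing V$. No regularity can be expected unless $\theta$ is bounded away from zero, as a dense family of planes with summable weights shows. Allard's regularity theorem \cite{allard, simon} is accordingly proved under the hypothesis
\begin{equation}
  \theta \geq 1 \qquad \Vert V \Vert\mbox{-almost everywhere.}
  \label{eqn:lower}
\end{equation}
It implies that the regular points are dense in the support, and leaves open whether almost every point is regular.

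This question has been approached from several directions. Allard \cite[8.1]{allard} and Brakke \cite[6.1]{brakke} showed that the answer is negative if \eqref{eqn:stationary} is weakened to a bound on the mean curvature. For stationary varifolds satisfying \eqref{eqn:lower}, Allard and Almgren \cite{aa} gave a positive answer when $m=1$. Work in higher dimensions has concentrated on integral varifolds. Hirsch and Spolaor \cite{hs} treated two-valued Lipschitz graphs; Becker-Kahn, Minter and Wickramasekera \cite{bmw} studied varifolds near a double plane; and Brena, De Lellis and Franceschini \cite{bdf} proved $C^\infty$ rectifiability. Brena, Decio and De Lellis \cite{bdd} recorded almost everywhere regularity as a conjecture and related it to unique continuation. Two recent preprints of OpenAI \cite{oai1, oai2} prove this conjecture, together with the sharp bound $\dim \sing V \leq m-1$, for all stationary integral varifolds in Euclidean space. On the side of examples, De Lellis, Hirsch and Spolaor \cite{dhs} have produced necks that accumulate at a flat singular point, but in an ambient metric of finite regularity. Kol\'a\v{r} \cite{kolar} has found a stationary rectifiable varifold in $\R^4$ with a non-conical tangent, but it violates \eqref{eqn:lower}.

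For the class in which Allard's theorem is stated, namely real multiplicities satisfying \eqref{eqn:lower}, neither a proof nor a counterexample seems to be known when $m \geq 2$. This paper settles the question in the negative, in every such dimension and every codimension. The examples are built from the following object.

\begin{defn} \label{defn:pocket}
Let $\Omega$ be a smooth surface with boundary, properly embedded in an open set $U \subset \R^3$, with outward unit conormal $n_0$, and let $0 < \alpha < \pi/2$. A \emph{pocket} of angle $\alpha$ for $\Omega$ is a pair of minimal surfaces with boundary $\Sigma^+$ and $\Sigma^-$, each properly embedded in $U$, such that:
\begin{enumerate}
  \item $\partial \Sigma^+ = \partial \Sigma^- = \partial \Omega$;
  \item their outward unit conormals satisfy $n_+ + n_- = 2 \cos\alpha \; n_0$.
\end{enumerate}
\end{defn}

\noindent The two sheets of a pocket are allowed to cross each other. If each is given multiplicity $\sec \alpha$, then together they pull on $\partial \Omega$ exactly as two copies of $\Omega$ would. The main point of the paper is that arbitrarily long and thin pockets exist, and this leads to the following result.

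\begin{mainthm}
Suppose $2 \leq m < n$ and $0 < \eps < 1$, and let $U = (-1,1)^m \times \R^{n-m}$. Then there exist stationary rectifiable $m$-varifolds $V_1$ and $V_2$ in $U$, of finite mass and with multiplicity in $(1, 1+\eps) \cup \{2\}$ almost everywhere, and relatively closed sets $F_k \subset \sing V_k$, with the following properties.
\begin{enumerate}
  \item $\Vert V_k \Vert (F_k) > (1-\eps) \Vert V_k \Vert (U)$ for $k=1,2$. In particular, $\Haus^m(\sing V_k) > 0$.
  \item $V_1$ is stable.
  \item $\Haus^m(F_2 \cap N) = 0$ for every real analytic $m$-dimensional submanifold $N$ of $\R^n$.
\end{enumerate}
\end{mainthm}

\medskip \noindent \textsc{Remarks:}
(1) The multiplicities are not integers, so there is no conflict with \cite{oai1}. After multiplication of $V_k$ by a constant, they can be taken in $G \cap [1,\infty)$ for any dense additive subgroup $G$ of $\R$; see Section 6.3. Multiplicities in a discrete subgroup are covered by \cite{oai1}. Hence discreteness of the group is exactly what is needed for almost everywhere regularity.
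(2) Minimal submanifolds of $\R^n$ are analytic. Thus $V_2$ also fails the weaker property of being carried by countably many minimal submanifolds.
(3) The examples are local, as is the question they answer. It is not claimed that they extend to all of $\R^n$.
\medskip

The method shares its use of the boundary with Butscher's regularization of two intersecting special Lagrangian submanifolds \cite{butscher}. There, an explicit model is inserted where two sheets meet, and a finite-dimensional obstruction is cancelled by a deformation that is available because the submanifolds have a boundary. Here the two sheets coincide. The model comes from the classical formula of Bj\"orling and Schwarz \cite{dhsau}; over a plane it is a L\'opez--Ros deformation \cite{lr}. The freedom at the boundary is exploited by polynomial approximation, a tool familiar in minimal surface theory from the work of Jorge and Xavier \cite{jx} and of Nadirashvili \cite{nad}. The idea of letting small modifications accumulate on a set of positive measure is that of the examples of Allard and Brakke.

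\medskip \noindent \textsc{Remark on the $m=1$ case:}
By \cite{aa}, the restriction $m \geq 2$ cannot be removed. The construction uses one direction across the pockets, in which they accumulate, and a second direction along them, in which each one reaches the boundary of $U$.

\section{Preliminaries}

\subsection{Outline of the Proof}

Almost all of the work takes place in the case $m=2$, $n=3$. Write $e_3 = (0,0,1)$, let $\Pi : \R^3 \rightarrow \R^2$ be the horizontal projection, and denote by $|\Sigma|$ the multiplicity one varifold of a rectifiable set $\Sigma$.

The starting point is a minimal graph, parametrized conformally by a square, and a Cantor set $K$ in one of the two coordinate intervals. Each gap of $K$ determines a band in the graph. In Section 3, a pocket is constructed inside any such band, for all sufficiently small angles. Two graphs will be used. The first is a plane, and leads to $V_1$. The second is chosen so that a pocket raises one side of the band relative to the other, and leads to $V_2$. In Section 4, the pockets belonging to all the gaps are glued in at once. The second variation is estimated in Section 5, and the singular set is examined in Section 6.

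The pockets are given by explicit formulae, and the only existence theorem required is the following one \cite[Theorem 20.5]{rudin}.

\begin{thm}[Mergelyan] \label{thm:mergelyan}
Let $\mathcal{A} \subset \C$ be a compact set with connected complement. Then every function that is continuous on $\mathcal{A}$ and holomorphic in its interior is a uniform limit on $\mathcal{A}$ of polynomials.
\end{thm}

\subsection{The Linearized Problem}

This section serves only as motivation. Let $\Omega$ be a band in the horizontal plane, and look for a pocket formed by the graphs of $\pm \alpha w + O(\alpha^2)$. To leading order, the requirements are
\begin{equation}
  \Delta w = 0 \quad \mbox{in } \Omega, \qquad w = 0 \quad \mbox{and} \quad |\nabla w| = 1 \quad \mbox{on } \partial \Omega \, .
  \label{eqn:linear}
\end{equation}
This overdetermined problem and its relation to minimal surfaces are studied in \cite{hhp, traizet}.

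By the maximum principle, \eqref{eqn:linear} has no solution when $\Omega$ is compact, so the band must run out to the boundary of $U$. There is no solution on the straight band $0 \leq x_2 \leq \pi$ either, because the conditions on the lower edge force $w = \pm x_2$. However, this function fails in one respect only: its value on the upper edge is a non-zero constant. That constant is the obstruction. On a band of finite length, it can be cancelled while moving the edges as little as desired. The corrected function is close to $x_2$ near the lower edge and to $x_2 - \pi$ near the upper edge. In between it has large oscillations, which are fed from the ends of the band. Their size does no harm, because $\alpha$ is chosen afterwards.

\subsection{Boundary Conditions}

If $\Sigma$ is a smooth surface with boundary, properly embedded in $U$, with mean curvature vector $\vec{H}$ and outward conormal $n$, then the divergence theorem reads
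\begin{equation}
  \delta |\Sigma| (Z) = - \int_\Sigma \vec{H} \cdot Z + \int_{\partial \Sigma} Z \cdot n \, .
  \label{eqn:div}
\end{equation}
The conditions of Definition \ref{defn:pocket} make the boundary terms cancel, even when infinitely many pockets are present.

\begin{prop} \label{prop:surgery}
Let $\Mbar$ be a smooth surface without boundary and of finite area, properly embedded in $U \subset \R^3$. Let $\Omega_1, \Omega_2, \ldots$ be disjoint closed domains in $\Mbar$ with smooth boundary, outside of which the mean curvature of $\Mbar$ vanishes. Suppose that $\Sigma_j^\pm$ is a pocket of angle $\alpha_j \leq \pi/4$ for $\Omega_j$, and that the pockets have finite total area. Then
\begin{equation}
  V = 2 \, \Big| \Mbar \setminus \bigcup_j \Omega_j \Big| + \sum_j \sec \alpha_j \, \big( |\Sigma_j^+| + |\Sigma_j^-| \big)
  \label{eqn:V}
\end{equation}
is a stationary rectifiable varifold in $U$.
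\end{prop}

\begin{proof}
A countable sum of rectifiable varifolds with finite total mass is rectifiable. Moreover,
\begin{equation}
  V = 2 |\Mbar| + \sum_j \Big( \sec \alpha_j \, |\Sigma_j^+| + \sec \alpha_j \, |\Sigma_j^-| - 2 |\Omega_j| \Big) \, ,
  \label{eqn:series}
\end{equation}
where the series converges in total variation. The first variation can therefore be computed term by term. By \eqref{eqn:div} and Definition \ref{defn:pocket}, the $j$-th term contributes $2 \int_{\Omega_j} \vec{H} \cdot Z$, where $\vec{H}$ is the mean curvature of $\Mbar$. These contributions add up to $2 \int_{\Mbar} \vec{H} \cdot Z$, which cancels the contribution of $2|\Mbar|$.
\end{proof}

\section{The Local Model}

\subsection{Minimal Strips with Common Edges}

Let $\zeta = u + \mi v$ be a complex variable and put $s = \me^{\zeta}$. For an entire function $h$, scalar or vector valued, set $h^*(\zeta) = \overline{h(\bar\zeta)}$. If $h$ has period $2\pi\mi$, then it has a Laurent expansion in $s$, and $h^*$ is obtained by conjugating the coefficients. The constant term of this expansion will be denoted by $\langle h \rangle$. The dot product is extended to $\C^3$ bilinearly.

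Call a pair of entire functions $(a,b)$ \emph{periodic} if $(a,b)(\zeta + 2\pi\mi) = \pm (a,b)(\zeta)$. Associate to it the Weierstrass vector
$$\Phi = \Phi(a,b) = \big( a^2 - b^2, \; -\mi (a^2 + b^2), \; 2ab \big)$$
and the three vectors
\begin{gather*}
  E_1 = \tfrac{1}{2} (\Phi + \Phi^*) \, , \qquad E_2 = \tfrac{\mi}{2} (\Phi - \Phi^*) \, , \\
  E_3 = \big( -ab^* - a^*b, \; \mi (ab^* - a^*b), \; aa^* - bb^* \big) \, .
\end{gather*}
Note that $\Phi = E_1 - \mi E_2$.

\begin{lemma} \label{lemma:frame}
If $(a,b)$ is periodic, then $E_1$, $E_2$ and $E_3$ have period $2\pi\mi$ and real Laurent coefficients, and
$$E_k \cdot E_l = (aa^* + bb^*)^2 \, \delta_{kl} \, .$$
\end{lemma}

\begin{proof}
Each $E_k$ is quadratic in $a, b, a^*, b^*$ and satisfies $E_k^* = E_k$, which gives the first two claims. Expanding the products gives
$$\Phi \cdot \Phi = \Phi \cdot E_3 = 0 \, , \qquad \Phi \cdot \Phi^* = 2 (aa^* + bb^*)^2 \, , \qquad E_3 \cdot E_3 = (aa^* + bb^*)^2 \, .$$
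Applying $*$ to the first two identities yields $\Phi^* \cdot \Phi^* = \Phi^* \cdot E_3 = 0$, and the last claim follows.
\end{proof}

Let $X_0 : \C \rightarrow \R^3$ be a primitive of $\Re (\Phi \, \dif \zeta)$. For $\alpha \in \R$, define
\begin{equation}
  X_\alpha(\zeta) = X_0(\zeta) + (\cos\alpha - 1) \, \Im \! \int_0^\zeta E_2 \, \dif \zeta + \sin \alpha \; \Im \! \int_0^\zeta E_3 \, \dif \zeta \, .
  \label{eqn:Xalpha}
\end{equation}
This is the Bj\"orling surface obtained by turning the tangent planes of $X_0$ through the angle $\alpha$ about the curve $v=0$. Periodicity causes the same thing to happen along the curve $v = \pi$, up to a translation.

\begin{prop} \label{prop:strip}
The map $X_\alpha$ is harmonic and weakly conformal. On both of the lines $v=0$ and $v=\pi$, the vectors $E_k$ are real and
\begin{equation}
  \partial_u X_\alpha = E_1 \, , \qquad \partial_v X_\alpha = \cos \alpha \, E_2 + \sin \alpha \, E_3 \, .
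  \label{eqn:conormal}
\end{equation}
Furthermore, $X_\alpha = X_0$ on the line $v=0$, while on the line $v = \pi$,
\begin{equation}
  X_\alpha = X_0 + \pi (\cos \alpha - 1) \langle E_2 \rangle + \pi \sin \alpha \, \langle E_3 \rangle \, .
  \label{eqn:period}
\end{equation}
\end{prop}

\begin{proof}
By construction,
$$\dif X_\alpha = \Re \Big[ \big( E_1 - \mi (\cos\alpha \, E_2 + \sin \alpha \, E_3) \big) \, \dif \zeta \Big] \, .$$
The vector multiplying $\dif\zeta$ is holomorphic, and its square vanishes by Lemma \ref{lemma:frame}. This proves the first assertion. On the two lines $s$ is real, hence so are the $E_k$, and \eqref{eqn:conormal} follows. Finally, if $h = \sum c_k s^k$ has real coefficients, then
$$\int_0^\zeta h \, \dif\zeta = c_0 \zeta + \sum_{k \neq 0} \frac{c_k}{k} (s^k - 1) \, .$$
The imaginary part of this expression is $0$ when $v=0$ and $\pi \langle h \rangle$ when $v = \pi$.
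\end{proof}

\noindent Thus the strips $X_\alpha$ and $X_{-\alpha}$, with $0<\alpha<\pi/2$, agree along both edges exactly when $\langle E_3 \rangle = 0$. This vector is the nonlinear form of the obstruction found in Section 2.2.

\subsection{The Base Surfaces}

The pockets will be glued into one of two minimal surfaces, which are treated simultaneously from now on.

\begin{defn} \label{defn:base}
The \emph{base surface} is $Y(z) = \Re \int_0^z \Phi(A,B) \, \dif z$, where the entire functions $A$, $B$ and an associated number $c$ are given by one of the following prescriptions.
\begin{align*}
  \mbox{\emph{Flat case:}} \quad & A = 1 \, , && B = 0 \, , && c = 0 \, . \\
  \mbox{\emph{Curved case:}} \quad & A = \me^{-3z/2} (\me^z + \mi) \, , && B = \tfrac{1}{2} \, \me^{z/2} (\me^z + \mi) \, , && c = 2 \, .
\end{align*}
\end{defn}

In the flat case, $Y(z) = (\Re z, \Im z, 0)$. In general, $\dif (Y_1 + \mi Y_2) = A^2 \dif z - \overline{B^2 \dif z}$, so the Jacobian of $\Pi Y$ is $|A|^4 - |B|^4$. This is positive at the origin in both cases. Fix $\sigma > 0$ such that $\Pi Y$ is an embedding of the square $[-3\sigma, 3\sigma]^2 \subset \C$. The image of this square under $Y$ is a minimal graph; let $\Lambda$ be a number strictly larger than its maximum slope. Finally, set
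$$Q = (-\sigma, \sigma)^2 \, , \qquad D = \Pi Y(Q) \, , \qquad U_0 = D \times \R \, .$$

\subsection{Removing the Obstruction}

Let $J \subset (-\sigma, \sigma)$ be an open interval and write its closed middle third as $[y, y + \pi\omega]$. Put
$$L = 2\sigma/\omega \, , \qquad R = [-L, L] \times [0, \pi] \, , \qquad \ell(\zeta) = \mi y + \omega \zeta \, .$$
The horizontal sides of $R$ will be called its \emph{edges} and the vertical sides its \emph{ends}. The map $\ell$ takes $R$ to a straight band that crosses $Q$ and protrudes on both sides. The next theorem is the key step of the paper. It shows that an arbitrarily small change in this band makes the obstruction vanish.

\begin{thm} \label{thm:obstruction}
For every $\eta > 0$ there are entire functions $f$ and $\phi$, with $f' = \phi^2$, such that:
\begin{enumerate}
  \item $|f - \ell|$, $|f' - \omega|$ and $|f''|$ are less than $\eta$ on $R$;
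  \item the pair $a = \phi \cdot (A \circ f)$, $b = \phi \cdot (B \circ f)$ is periodic, and satisfies
  $$\langle E_3 \rangle = 0 \qquad \mbox{and} \qquad \langle E_2 \rangle = - c \, e_3 \, .$$
\end{enumerate}
\end{thm}

\begin{proof}
Let $R' = [-L-1, L+1] \times [-1, \pi+1]$ and $\mathcal{A} = \exp (R')$. Since $\pi + 2 < 2\pi$, the set $\mathcal{A}$ is a closed annular sector with connected complement, and $0 \notin \mathcal{A}$. By the Cauchy estimates, property (1) holds as soon as $f$ is uniformly close enough to $\ell$ on $R'$.

\medskip \noindent \textsc{Case 1:} the flat case. \medskip

For a polynomial $q$, set
$$\phi = s \, q(s) \qquad \mbox{and} \qquad f(\zeta) = \mi y + \int_0^\zeta \phi^2 \, \dif \zeta \, .$$
By Theorem \ref{thm:mergelyan}, $q$ can be chosen arbitrarily close to $\sqrt{\omega}/s$ on $\mathcal{A}$, and this gives (1). The pair $(a,b) = (\phi, 0)$ is periodic. Both $a$ and $a^*$ are polynomials in $s$ without constant term, so $\langle E_2 \rangle = \langle E_3 \rangle = 0$.

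\medskip \noindent \textsc{Case 2:} the curved case. \medskip

For a polynomial $q$, set
$$\phi = 1 + s^4 q(s) \, , \qquad P_q(s) = \int_0^s \big( 2 x^3 q(x) + x^7 q(x)^2 \big) \, \dif x \, , \qquad f(\zeta) = \zeta + P_q(s) \, .$$
Then $f' = 1 + s P_q'(s) = \phi^2$.

Let $\zeta_0 = -L-1$ and $s_0 = \me^{\zeta_0}$. The segment $[0, s_0]$ meets $\mathcal{A}$ only at $s_0$, and $\mathcal{A} \cup [0, s_0]$ has connected complement. Given $\mu \in \C$, define a continuous function $q_0$ on this set by
$$q_0(s) = \frac{\sqrt{\omega} - 1}{s^4} \quad \mbox{on } \mathcal{A} \, , \qquad q_0(s) = q_0(s_0) + \mu (s_0 - s) \quad \mbox{on } [0, s_0] \, .$$
The number $P_{q_0}(s_0)$, computed along the segment, is a quadratic polynomial in $\mu$ with leading coefficient $\int_0^{s_0} x^7 (s_0 - x)^2 \dif x > 0$. Hence $\mu$ can be chosen so that $\zeta_0 + P_{q_0}(s_0) = \ell(\zeta_0)$. Now let polynomials $q$ converge uniformly to $q_0$, as Theorem \ref{thm:mergelyan} permits. Then $f(\zeta_0) \rightarrow \ell(\zeta_0)$ and $f' \rightarrow \omega$ uniformly on $R'$, which gives (1).

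It remains to compute the constant terms. Let $O(s^k)$ denote an entire function of $s$ that vanishes to order at least $k$ at the origin. Since $\phi = 1 + O(s^4)$ and $P_q = O(s^4)$,
$$a = \me^{-3\zeta/2} \big( s + \mi + O(s^4) \big) \qquad \mbox{and} \qquad b = \tfrac{1}{2} \, \me^{\zeta/2} \big( s + \mi + O(s^4) \big) \, .$$
Both functions change sign under $\zeta \mapsto \zeta + 2\pi\mi$, so the pair is periodic. The products $b^2$ and $bb^*$ are $O(s)$, while
\begin{align*}
  a^2 &= s^{-3} \big( s^2 + 2\mi s - 1 + O(s^4) \big) \, , & aa^* &= s^{-3} \big( s^2 + 1 + O(s^4) \big) \, , \\
  2ab &= s^{-1} \big( s^2 + 2\mi s - 1 + O(s^4) \big) \, , & 2ab^* &= s^{-1} \big( s^2 + 1 + O(s^4) \big) \, ,
\end{align*}
and $a^*b = (ab^*)^*$. The only one of these with a constant term is $2ab$. Therefore $\langle E_3 \rangle = 0$ and $\langle \Phi \rangle = 2\mi \, e_3$, and so $\langle E_2 \rangle = - \Im \langle \Phi \rangle = -2 e_3$.
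\end{proof}

\subsection{Properties of $X_\alpha$}

Fix $\eta \leq \omega/2$, and take $f$ and $(a,b)$ from Theorem \ref{thm:obstruction}. Because $\Phi$ is quadratic, $\Phi(a,b) = f' \cdot \Phi(A,B) \circ f$. Thus one can take $X_0 = Y \circ f$ in \eqref{eqn:Xalpha}. Proposition \ref{prop:strip} then gives
\begin{equation}
  \begin{aligned}
    X_\alpha &= Y \circ f && \mbox{on the lower edge of $R$,} \\
    X_\alpha &= Y \circ f + \pi c \, (1 - \cos \alpha) \, e_3 && \mbox{on the upper edge of $R$.}
  \end{aligned}
  \label{eqn:edges}
\end{equation}
No bound on $E_2$ or $E_3$ in the interior of $R$ has been obtained, and none is needed. These are now fixed entire functions, so $X_\alpha \rightarrow X_0$ smoothly on $R$ as $\alpha \rightarrow 0$.

\begin{prop} \label{prop:graph}
Let $S = f(R) \cap Q$.
\begin{enumerate}
  \item The images of the edges of $R$ cross $Q$ as two disjoint graphs over $(-\sigma, \sigma)$, and $S$ is the closed band between them. It is contained in $(-\sigma, \sigma) \times J$, and its interior contains $(-\sigma, \sigma) \times [y + \omega, y + 2\omega]$.
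  \item If $|\alpha|$ is sufficiently small, then $X_\alpha$ is an embedding of $R$, and $X_\alpha(R) \cap U_0$ is a minimal surface with boundary, properly embedded in $U_0$. It is a graph over $\Pi Y(S)$ with slope at most $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $R$ is convex and $|f' - \omega| < \omega/2$, the map $f$ is injective on $R$ and $\Re f$ increases along horizontal segments. Since $|f - \ell| < \omega/2 < \sigma$, the set $f(R)$ lies in $(-3\sigma, 3\sigma) \times J$, and the two ends are mapped into $\Re z < -\sigma$ and $\Re z > \sigma$ respectively. Hence the images of the horizontal segments of $R$ cross $Q$ as a continuous family of disjoint graphs. The first and last of these are within $\omega/2$ of the heights $y$ and $y + \pi\omega$. This proves (1).

It follows that $\Pi X_0 = \Pi Y \circ f$ is an embedding of $R$ which maps the ends outside $\bar{D}$, and that $X_0(R)$ has slope less than $\Lambda$. These are open conditions in the $C^1$ topology, so they hold for $X_\alpha$ on an interval of angles about zero. On the edges, $\Pi X_\alpha = \Pi X_0$ by \eqref{eqn:edges}. Thus the winding number of $\Pi X_\alpha (\partial R)$ about a point of $D$ not on the image of the edges does not depend on $\alpha$ in this interval. Consequently,
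$$\Pi X_\alpha(R) \cap D = \Pi X_0(R) \cap D = \Pi Y(S) \, .$$
Minimality follows from Proposition \ref{prop:strip}, and properness from the compactness of $R$.
\end{proof}

\subsection{The First Eigenvalue of the Strip}

One further estimate is needed for the proof of stability. By the Poincar\'e and trace inequalities, there is a number $\lambda > 0$, depending only on $L$, such that
\begin{equation}
  \int_R |\nabla g|^2 \, \dif u \, \dif v \geq \lambda \int_R g^2 \, \dif u \, \dif v + \lambda \int_{\mathrm{edges}} g^2 \, \dif u
  \label{eqn:poincare}
\end{equation}
for all smooth $g$ vanishing on the ends of $R$. Note that $\lambda$ is known before $\eta$ has to be chosen.

\begin{prop} \label{prop:eigen}
In the flat case, suppose also that $\eta \leq \lambda \omega / 2$. If $|\alpha|$ is sufficiently small, then $\Sigma = X_\alpha(R) \cap U_0$ satisfies
$$\int_\Sigma |\nabla g|^2 \geq \int_\Sigma |\II|^2 g^2 + \int_{\partial \Sigma} |\kappa| \, g^2$$
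for every smooth function $g$ on $\Sigma$ with compact support in $U_0$. Here $\II$ is the second fundamental form of $\Sigma$ and $\kappa$ is the curvature of the plane curves $\partial \Sigma$.
\end{prop}

\begin{proof}
Pull $g$ back to $R$ and extend it by zero. The Dirichlet integral is unchanged because $X_\alpha$ is conformal. If $\nu_\alpha$ is the unit normal of $X_\alpha$, then $|\II|^2$ times the area element is $|\nabla \nu_\alpha|^2 \dif u \, \dif v$. Since $\nu_0$ is constant, $|\nabla \nu_\alpha|^2 \leq \lambda$ on $R$ for small $|\alpha|$. By \eqref{eqn:edges}, the boundary curves are parametrized by $f$. Hence $|\kappa|$ times the length element is $|\Im (f''/f')| \, \dif u$, and $|f''/f'| \leq 2\eta/\omega \leq \lambda$. The result now follows from \eqref{eqn:poincare}.
\end{proof}

\section{The Gluing Construction}

\subsection{The Approximate Solution}

Let $K \subset (-\sigma, \sigma)$ be a Cantor set, that is, a non-empty compact set with no interior and no isolated points. Let $J_1, J_2, \ldots$ be the bounded components of $\R \setminus K$. Apply the results of Section 3 to each $J_j$, with $\eta$ as small as Propositions \ref{prop:graph} and \ref{prop:eigen} require. Denote the resulting objects by $y_j$, $\omega_j$, $R_j$, $f_j$, $S_j$ and $X_{j, \alpha}$.

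Fix a smooth non-decreasing function $\chi$ that equals $0$ on $(-\infty, 1]$ and $1$ on $[2, \infty)$, and put $\chi_j(y) = \chi \big( (y - y_j)/\omega_j \big)$. Then choose $\alpha_j \in (0, \pi/4)$ so small that:
\begin{itemize}
  \item the conclusions of Proposition \ref{prop:graph}, and in the flat case of Proposition \ref{prop:eigen}, hold for the angles $\pm \alpha_j$;
  \item $\sec \alpha_j < 1 + \eps$;
  \item the number $h_j = \pi c \, (1 - \cos \alpha_j)$ satisfies $h_j \Vert \chi_j \Vert_{C^j} \leq 2^{-j}$.
\end{itemize}
Each of these conditions is an upper bound on $\alpha_j$ alone.

According to \eqref{eqn:edges}, the $j$-th pair of strips joins the base surface to a copy of it raised by $h_j$. The approximate solution interpolates between all these copies.

\begin{defn} \label{defn:Mbar}
Let $t = \sum_j h_j \chi_j$ and $\Ybar(z) = Y(z) + t(\Im z) \, e_3$. The \emph{approximate solution} is $\Mbar = \Ybar(Q)$. Its subsets $\Omega_j$ and $F$ are defined by
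$$\Omega_j = \Ybar(S_j) \qquad \mbox{and} \qquad F = \Ybar \big( (-\sigma, \sigma) \times K \big) \, .$$
\end{defn}

\noindent In the flat case $t = 0$, and $\Mbar$ is simply a horizontal square.

\begin{lemma} \label{lemma:Mbar}
The function $t$ is smooth, and all its derivatives vanish on $K$. In the curved case, its restriction to $K$ is strictly increasing. The surface $\Mbar$ is a smooth graph over $D$ of finite area. Outside $\bigcup_j \Omega_j$, its mean curvature vanishes and its slope is at most $\Lambda$.
\end{lemma}

\begin{proof}
The series for $t$ converges in every $C^k$ norm. Differentiating term by term shows that all derivatives of $t$ vanish outside $\bigcup_j [y_j + \omega_j, y_j + 2\omega_j]$. By Proposition \ref{prop:graph}, this applies to the points of $K$, and to $\Im z$ whenever $z \in Q \setminus \bigcup_j S_j$. At such a point $z$, the maps $\Ybar$ and $Y$ have the same derivatives of all positive orders, which gives the statements about $\Mbar$. Finally, there is a gap $J_j$ between any two points of $K$, and $h_j > 0$ in the curved case.
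\end{proof}

\subsection{Construction of $V$}

Let $t_j$ be the value of $t$ at the lower endpoint of $J_j$, and define
$$\Sigma_j^\pm = \big( X_{j, \pm\alpha_j}(R_j) + t_j e_3 \big) \cap U_0 \, .$$

\begin{thm} \label{thm:V}
The pair $\Sigma_j^\pm$ is a pocket of angle $\alpha_j$ for $\Omega_j$, and the varifold $V$ given by \eqref{eqn:V} is stationary in $U_0$. Its multiplicity lies in $(1, 1+\eps) \cup \{2\}$ almost everywhere. The image of $\Vert V \Vert$ under $\Pi$ has a density with respect to Lebesgue measure on $D$ that lies between $2$ and $4\sqrt{1 + \Lambda^2}$.
\end{thm}

\begin{proof}
On $J_j$ one has $t = t_j + h_j \chi_j$. Thus $\Ybar = Y + t_j e_3$ near the lower boundary curve of $S_j$, and $\Ybar = Y + (t_j + h_j) e_3$ near the upper one. Comparison with \eqref{eqn:edges} shows that $\partial \Sigma_j^\pm = \partial \Omega_j$. By \eqref{eqn:conormal} and Lemma \ref{lemma:frame}, the outward conormals along the upper curve are
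$$n_0 = \frac{E_2}{|E_2|} \qquad \mbox{and} \qquad n_\pm = \frac{\cos \alpha_j \, E_2 \pm \sin \alpha_j \, E_3}{|E_2|} \, .$$
Along the lower curve they are given by the negatives of the same expressions. In both cases $n_+ + n_- = 2 \cos \alpha_j \, n_0$, so $\Sigma_j^\pm$ is a pocket.

The sets $\Pi \Omega_j$ are disjoint. Over $\Pi \Omega_j$, the varifold consists of two graphs of slope at most $\Lambda$, each with weight $\sec \alpha_j \in (1,2)$. Over the rest of $D$ it consists of one such graph with weight $2$. This gives the bounds on the projected measure. In particular the pockets have finite total area, and Proposition \ref{prop:surgery} shows that $V$ is stationary.

The sheets $\Sigma_j^\pm$ are graphs of analytic functions on the interior of $\Pi \Omega_j$, which is connected. These functions are different because $n_+ \neq n_-$. The sheets therefore meet in a set of area zero, and the multiplicity on them is $\sec \alpha_j$ almost everywhere.
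\end{proof}

\section{Analysis of the Second Variation}

\subsection{The Second Variation of a Surface with Boundary}

Let $\tau_1, \ldots, \tau_m$ be an orthonormal basis of a tangent plane of a stationary rectifiable varifold, and write $Z_{kl} = D_{\tau_k} Z \cdot \tau_l$. The second derivative of mass along the flow of $Z$ is the integral of
\begin{equation}
  \mathcal{Q}(Z) = \sum_k \big| (D_{\tau_k} Z)^\perp \big|^2 + 2 \sum_{k < l} \big( Z_{kk} Z_{ll} - Z_{kl} Z_{lk} \big)
  \label{eqn:Q}
\end{equation}
with respect to $\Vert V \Vert$. This is the formula of \cite[\S 9]{simon}, in which the acceleration term integrates to zero by \eqref{eqn:stationary}.

\begin{lemma} \label{lemma:second}
Let $\Sigma$ be a minimal surface with boundary, properly embedded in $U_0$, with unit normal $\nu$ and outward conormal $n$. Let $\tau$ be a unit tangent of $\partial \Sigma$, and let a prime denote differentiation along $\tau$. If $Z$ has compact support in $U_0$, and $Z = W + g \nu$ along $\Sigma$ with $W$ tangential, then
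\begin{align*}
  \int_\Sigma \mathcal{Q}(Z) &= \int_\Sigma \big( |\nabla g|^2 - |\II|^2 g^2 \big) + \int_{\partial \Sigma} g \, \II(W, n) \\
  &\qquad + \int_{\partial \Sigma} \big( (Z \cdot n)(Z' \cdot \tau) - (Z \cdot \tau)(Z' \cdot n) \big) \, .
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal{S} = -D\nu$ be the shape operator, so that $\II(W, \cdot) = \mathcal{S}W$. The normal part of $DZ$ is $\nabla g + \mathcal{S}W$ and the tangential part is $\nabla W - g \mathcal{S}$. Since $\tr \mathcal{S} = 0$,
$$\mathcal{Q}(Z) = |\nabla g + \mathcal{S}W|^2 + (\Div W)^2 - \tr \big( (\nabla W)^2 \big) + 2 g \tr (\mathcal{S} \, \nabla W) - |\II|^2 g^2 \, .$$
The Codazzi and Gauss equations of a minimal surface give
\begin{align*}
  \Div (g \, \mathcal{S}W) &= \nabla g \cdot \mathcal{S}W + g \tr (\mathcal{S} \, \nabla W) \, , \\
  \Div \big( (\Div W) W - \nabla_W W \big) &= (\Div W)^2 - \tr \big( (\nabla W)^2 \big) + |\mathcal{S}W|^2 \, .
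\end{align*}
Thus $\mathcal{Q}(Z)$ differs from $|\nabla g|^2 - |\II|^2 g^2$ by a divergence, whose boundary integrand is
$$2 g \, \II(W,n) + (W \cdot n)(\nabla_\tau W \cdot \tau) - (W \cdot \tau)(\nabla_\tau W \cdot n) \, .$$
Now substitute $\nabla_\tau W = (Z')^\top + g \, \mathcal{S}\tau$. Because $\II(\tau, \tau) = -\II(n,n)$, the terms arising from $g \, \mathcal{S}\tau$ add up to $-g \, \II(W,n)$, and the formula follows.
\end{proof}

\subsection{Stability in the Flat Case}

\begin{thm} \label{thm:stable}
In the flat case, the varifold $V$ of Theorem \ref{thm:V} is stable in $U_0$.
\end{thm}

\begin{proof}
Integrate $\mathcal{Q}(Z)$ against the series \eqref{eqn:series} and apply Lemma \ref{lemma:second} to each surface. The last integral in the lemma is linear in $n$, so these integrals cancel within each term of the series by Definition \ref{defn:pocket}. The surfaces $\Mbar$ and $\Omega_j$ are planar, and what is left of their contributions is
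$$2 \int_{\Mbar \setminus \bigcup \Omega_j} |\nabla (Z \cdot e_3)|^2 \geq 0 \, .$$
It is therefore enough to prove, for each $j$, that
\begin{equation}
  \sum_\pm \int_{\Sigma_j^\pm} \big( |\nabla g_\pm|^2 - |\II_\pm|^2 g_\pm^2 \big) + \int_{\partial \Omega_j} \sum_\pm g_\pm \, \II_\pm (W_\pm, n_\pm) \geq 0 \, .
  \label{eqn:goal}
\end{equation}

Write $\alpha = \alpha_j$. On either component of $\partial \Omega_j$, after interchanging the labels of the sheets if necessary,
$$n_\pm = \cos \alpha \, n_0 \pm \sin \alpha \, e_3 \qquad \mbox{and} \qquad \nu_\pm = \mp \sin \alpha \, n_0 + \cos \alpha \, e_3 \, .$$
The curve is horizontal, so $\tau' = \kappa n_0$ and $n_0' = -\kappa \tau$. Hence
$$\II_\pm(\tau, n_\pm) = 0 \qquad \mbox{and} \qquad \II_\pm(n_\pm, n_\pm) = -\II_\pm(\tau, \tau) = \pm \kappa \sin \alpha \, .$$
Put $\xi = Z \cdot n_0$ and $\beta = Z \cdot e_3$. Then $g_\pm = \beta \cos \alpha \mp \xi \sin \alpha$ and $W_\pm \cdot n_\pm = \xi \cos \alpha \pm \beta \sin \alpha$, so that
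$$\sum_\pm g_\pm \, \II_\pm(W_\pm, n_\pm) = 2 \kappa \sin^2 \! \alpha \, \cos \alpha \; (\beta^2 - \xi^2) \, .$$
Since $\alpha < \pi/4$, the absolute value of this expression is at most
$$2 |\kappa| \big( \beta^2 \cos^2 \alpha + \xi^2 \sin^2 \alpha \big) = |\kappa| \, (g_+^2 + g_-^2) \, .$$
Inequality \eqref{eqn:goal} now follows from Proposition \ref{prop:eigen}, applied to each sheet.
\end{proof}

\section{The Singular Set}

\subsection{Location of the Singularities}

\begin{prop} \label{prop:singular}
In both the flat and the curved case, $F$ is a relatively closed subset of $U_0$ contained in $\sing V$.
\end{prop}

\begin{proof}
The set $F$ is a continuous graph over a relatively closed subset of $D$. Over the open set $\Pi Y \big( (-\sigma, \sigma) \times J_j \big)$, only the $j$-th pocket is present. Near a point of $\partial \Omega_j$, the support of $V$ thus consists of three half-discs, which leave $\partial \Omega_j$ in the distinct directions $n_0$, $-n_+$ and $-n_-$. Hence $\partial \Omega_j \subset \sing V$.

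Any open interval that meets $K$ contains two points of $K$, and therefore contains a whole gap $J_j$. The boundary curves of $S_j$ cross all of $Q$ within $(-\sigma, \sigma) \times J_j$. It follows that every point of $F$ is a limit of points of the curves $\partial \Omega_j$. Since $\sing V$ is closed, the proposition is proved.
\end{proof}

\noindent \textsc{Remark:} In the flat case $F = (-\sigma, \sigma) \times K \times \{0\}$, and the rest of the singular set consists of the curves $\partial \Omega_j$ and the curves along which the sheets of a pocket cross. Thus $\dim \sing V = 1 + \dim K$, which can be any number in $[1,2]$. Moreover, each pocket lies at a positive distance from $F$. By decreasing the $\alpha_j$, one can therefore arrange that $|x_3| \leq \exp \big( -1/\mathrm{dist}(x_2, K) \big)$ on the support. The varifold then has contact of infinite order with a plane at every point of $F$, without lying in that plane near any of them.

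\subsection{Intersections with Analytic Submanifolds}

To pass to higher dimensions, write $\R^n = \R^3 \times \R^{m-2} \times \R^{n-m-1}$ and set
$$\hat{V} = V \times \R^{m-2} \times \{0\} \qquad \mbox{and} \qquad \hat{F} = F \times \R^{m-2} \times \{0\} \, .$$
By Fubini's theorem, $\hat{V}$ is stationary in $U_0 \times \R^{n-3}$. It has the same multiplicities as $V$, and the proof of Proposition \ref{prop:singular} shows that $\hat{F} \subset \sing \hat{V}$.

\begin{prop} \label{prop:analytic}
In the curved case, $\Haus^m(\hat{F} \cap N) = 0$ for every real analytic $m$-dimensional submanifold $N$ of $\R^n$.
\end{prop}

\begin{proof}
It suffices to treat embedded $N$. Parametrize $\Mbar \times \R^{m-2} \times \{0\}$ by the smooth map $\Gamma(z,x) = (\Ybar(z), x, 0)$. If the proposition is false, then $\mathcal{E} = \Gamma^{-1}(\hat{F} \cap N)$ has positive Lebesgue measure, and so contains a point of density $(z_0, x_0)$. Let $t_0 = t(\Im z_0)$ and
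$$\Gamma_0(z,x) = (Y(z) + t_0 e_3, x, 0) \, .$$
This map is an analytic embedding. By Lemma \ref{lemma:Mbar}, it has the same Taylor series as $\Gamma$ at $(z_0, x_0)$.

Near $p = \Gamma(z_0, x_0)$, write $N$ as the zero set of an analytic submersion $\Psi$. The smooth map $\Psi \circ \Gamma$ vanishes on $\mathcal{E}$, and hence vanishes to infinite order at $(z_0, x_0)$. Indeed, a lowest non-zero Taylor term would make it non-zero near the vertex of an open cone, contrary to the choice of a point of density. The analytic map $\Psi \circ \Gamma_0$ therefore vanishes identically near $(z_0, x_0)$. Since the dimensions agree, $N$ coincides near $p$ with the image of $\Gamma_0$.

Now $\Pi Y$ is injective, so $\Gamma(z,x)$ lies in the image of $\Gamma_0$ only if $t(\Im z) = t_0$. As $t$ is strictly increasing on $K$, the set $\mathcal{E}$ is contained near $(z_0, x_0)$ in the hyperplane $\Im z = \Im z_0$. This is impossible at a point of density.
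\end{proof}

\subsection{Conclusion of the Proof}

Two points remain: stability must be carried over to the product, and the domain must be normalized.

\medskip \noindent \textsc{Stability of $\hat{V}$} \medskip

Consider the flat case. In \eqref{eqn:Q}, take $\tau_1$ and $\tau_2$ tangent to $V$, and let $\tau_3, \ldots, \tau_m$ be the coordinate directions of $\R^{m-2}$. For $l \geq 3$, write $\partial_l = D_{\tau_l}$ and $Z^l = Z \cdot \tau_l$.

On each slice parallel to $V$, the terms of $\mathcal{Q}(Z)$ involving only the indices $1$ and $2$ are at least the integrand $\mathcal{Q}$ of the $\R^3$-component of $Z$. Their integral is non-negative by Theorem \ref{thm:stable}. The terms with $3 \leq k < l$ are Jacobians of compactly supported maps, and integrate to zero. For fixed $l \geq 3$, the terms with $k = 1, 2$ add up to twice
$$(\Div_V Z) \, \partial_l Z^l - \nabla^V Z^l \cdot \partial_l Z \, ,$$
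where $\Div_V$ and $\nabla^V$ are taken along $V$. Integrating the first product by parts in the direction $\tau_l$ turns this into $-\Div_V (Z^l \, \partial_l Z)$, which has integral zero because $V$ is stationary. The remaining terms are squares. Hence $\hat{V}$ is stable.

\medskip \noindent \textsc{Size of the Singular Set} \medskip

Choose the Cantor set $K$ to have positive length. In either case $\Pi F$ then has positive area, and so has a point of density $p \in D$. Let $D_r = p + (-r,r)^2$. The part of $V$ lying over $\Pi F$ is $2|F|$. Consequently, the bounds of Theorem \ref{thm:V} give
$$\frac{\Vert V \Vert \big( (D_r \times \R) \setminus F \big)}{\Vert V \Vert (D_r \times \R)} \leq 2 \sqrt{1 + \Lambda^2} \; \frac{\mathrm{Area}(D_r \setminus \Pi F)}{\mathrm{Area}(D_r)} \, ,$$
which is less than $\eps$ when $r$ is small. Fix such an $r$, and restrict $\hat{V}$ and $\hat{F}$ to $D_r \times \R \times (-r,r)^{m-2} \times \R^{n-m-1}$. A translation, a dilation and a permutation of the coordinates carry this set to $U$. Let $V_1$, $F_1$ be the results in the flat case and $V_2$, $F_2$ the results in the curved case. Property (1) of the Main Theorem has just been verified, property (2) was proved above, and property (3) is Proposition \ref{prop:analytic}. \hfill \qedsymbol

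\medskip \noindent \textsc{Remark:} Let $G$ be a dense additive subgroup of $\R$ and choose $\gamma \in G$ with $\gamma \geq 1$. The angles in Section 4.1 are subject only to upper bounds, so they can be chosen with $\gamma \sec \alpha_j \in G$. The varifolds $\gamma V_1$ and $\gamma V_2$ then have multiplicities in $G \cap [1, \infty)$, as claimed in the Introduction.

\end{document}
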